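\documentclass[10pt]{IEEEtran}
\usepackage{times,amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\F{{\mathbb F}}
\newcommand\cC{{\mathcal C}}\newcommand\cE{{\mathcal E}}
\newcommand\cF{{\mathcal F}}\newcommand\cG{{\mathcal G}}
\newcommand\cH{{\mathcal H}}\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}\newcommand\cT{{\mathcal T}}
\newcommand\cV{{\mathcal V}}
\newcommand\pk{{\mathfrak p}}\newcommand\up{{\mathfrak u}}
\DeclareMathOperator\dv{div}\DeclareMathOperator\Car{Car}

\begin{document}
\sloppy
\title{Codes on the Tsfasman--Vl\u{a}du\c{t}--Zink bound with encoders of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a field of square size $q$, algebraic geometry (AG) codes attain the Tsfasman--Vl\u{a}du\c{t}--Zink bound $R+\delta\ge 1-1/(\sqrt q-1)$. A recent algorithm of M.~Li encodes such codes of length $N$ with $N(\log N)^{2+o(1)}$ operations. We show that $O(N)$ operations suffice. For every square $q\ge16$ we describe an asymptotically optimal tower of curves on which every code whose divisor has degree at least $2g-2+\epsilon N$ and less than $N$ has an encoding circuit of linear size. This covers all the points of the bound with $R>1/(\sqrt q-1)$. The encoder relies on interpolation along the recovering sets of locally recoverable codes on a tower of surfaces that contains the curves. We also obtain locally recoverable AG codes with encoders of linear size.
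\end{abstract}

\section{Introduction: Encoding AG Codes}
Let $X$ be a curve of genus $g$ over $\F=\F_q$, let $S$ be a set of $N$ rational points of $X$ (also viewed as a divisor), and let $G$ be a divisor whose support avoids $S$. If $2g-2<\deg G<N$, then the code
$$\cC(G)=\{(f(P),P\in S): f\in L(G)\}$$
has dimension $k=\deg G+1-g$ and distance at least $N-\deg G$. For square $q$ there are curves that meet the Drinfeld--Vl\u{a}du\c{t} bound $\limsup N/g\le\sqrt q-1$ \cite{DV,TVZ,GS}. The rate and relative distance of the resulting codes asymptotically satisfy the Tsfasman--Vl\u{a}du\c{t}--Zink (TVZ) bound
\begin{equation}\label{eq:tvz}
R+\delta\ge1-\frac1{\sqrt q-1},
\end{equation}
which exceeds the Gilbert--Varshamov (GV) bound on an interval of rates if $q\ge49$.

We measure the cost of encoding as follows. A {\em circuit} is a sequence of gates, each computing an $\F$-linear combination of two inputs or earlier gates, and its {\em size} is the number of gates. An {\em encoder} is a circuit that computes a bijection from $\F^k$ to the code. The field is fixed, so the size also bounds the number of bit operations up to a constant factor.

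Encoders of size $O(N)$ are known for asymptotically good codes \cite{Spi} and for codes on the GV bound \cite{DI}. For codes on the TVZ bound, the generator matrices found in \cite{Shum} give size $O(N^2)$. Narayanan and Weidner \cite{NW} obtained subquadratic encoders for codes that beat the GV bound but fall short of \eqref{eq:tvz}. Quasi-linear encoders for various classes of curves appear in \cite{BRS,CG,LLMWX}. The closest result is due to M.~Li \cite{Li}. It gives $N(\log N)^{2+o(1)}$ operations for one-point codes on the Garcia--Stichtenoth tower, and $O(N\log N)$ operations for another family above the GV bound.

Here we attain \eqref{eq:tvz} with encoders of size $O(N)$, which is the best possible order (Theorem~\ref{thm:main} and Proposition~\ref{prop:tvz}). The starting point is the locally recoverable (LRC) codes with two recovering sets of Barg, Tamo and Vl\u{a}du\c{t} \cite{BTV}; see also \cite{TB}. We place the curves on a tower of surfaces whose rational points are partitioned into lines in two ways. The $q$th power map packs a problem on one level of the tower into a single problem, of higher degree, on the preceding level. Interpolation along the lines then brings the degree back to its original value. As in \cite{Spi}, what remains is one recursive call on a smaller instance.

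Like \cite{Li}, we compute with truncated Laurent expansions at split points and use transposition. The recursion in \cite{Li} makes as many calls as the degree of a step of the tower, so each of its levels costs at least $N$. Codes of positive rate with Reed--Solomon (RS) constraints of low rate were recently constructed in \cite{KT,GJ,Coset}, partly in response to \cite{DLZ}. Our codes on surfaces are of the same type, but we do not use the results of these papers.

\section{LRC codes on a tower of surfaces}
Throughout, $q=\ell^2$, where $\ell\ge4$ is a power of a prime $p$, and $\nu=q-2\ell\ge q/2$. Our objects are indexed by a {\em level} $n\ge0$. Constants may depend on $q$ and on parameters declared fixed, but not on $n$ or $G$. A sequence of linear maps is called {\em fast} if it has circuits of size $O(q^n)$. For instance, a direct sum of $O(q^n)$ maps between spaces of bounded dimension is fast.

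\subsection{The tower}
Put $s=x^q-x$ and $t=y^q-y$. Let $z=\sum_{i\ge0}z_ic^i$ be a series in a formal variable $c$ with $z_0=x$, and write $z^\sigma=\sum z_i^qc^i$. Consider the equation
\begin{equation}\label{eq:tower}
z^\sigma=\frac{z+s}{1+c\,t^\ell(z+s)}.
\end{equation}
This is Lang's equation for a product of two unipotent $2\times2$ matrices, written in a projective coordinate. Its coefficient at $c^i$, $i\ge1$, expresses $z_i^q-z_i$ as a polynomial in $x,y,z_1,\dots,z_{i-1}$. Let $R_n$ be the quotient of $\F[x,y,z_1,\dots,z_n]$ by the first $n$ of these relations.

The ring $R_n$ is free of rank $q$ and \'etale over $R_{n-1}$, with Galois automorphisms $\tau_\gamma:z_n\mapsto z_n+\gamma$, $\gamma\in\F$. Its set of rational points is $\Sigma_n=\F^{n+2}$, and its completion at each of them is $\F[[s,t]]$.

\subsection{Lines}
In the rings $\cV=\F[y][[s]]$ and $\cH=\F[x][[t]]$ put
$$\deg(y^js^a)=j-2\ell a,\qquad \deg(x^jt^b)=j-2\ell b.$$
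The degree of a series is the supremum of the degrees of its monomials. A {\em vertical line} is a homomorphism of $\F[y,s]$-algebras $R_n\to\cV$. Its $q$ points are obtained by setting $s=0$ and $y\in\F$. Similarly, a {\em horizontal line} is a homomorphism of $\F[x,t]$-algebras $R_n\to\cH$.

\begin{lemma}\label{lem:lines}
Each line of level $n-1$ extends to $q$ lines of level $n$. Every point of $\Sigma_n$ lies on exactly one line of each kind. The image of any $f\in R_n$ under any line has finite degree.
\end{lemma}
\begin{IEEEproof}
For vertical lines, put $Y=cy^\ell$ and substitute $z=\zeta/(1+Y\zeta)$. This is a unipotent triangular change of the variables $z_i$ over $\F[y]$. Since $t^\ell=y^{\ell q}-y^\ell$, equation \eqref{eq:tower} gives $1/\zeta^\sigma=1/(z+s)-Y$, that is,
$$\zeta^\sigma-\zeta=\frac{s(1+Y\zeta)^2}{1-sY(1+Y\zeta)}.$$
Thus $\zeta_i^q-\zeta_i=\phi_i$, where $\phi_i$ is divisible by $s$ and is a polynomial in $s,sy^\ell,sy^{2\ell},\zeta_0,\dots,\zeta_{i-1}$. By induction, $\deg\phi_i\le0$, and the equation has the $q$ solutions $\gamma-\phi_i-\phi_i^q-\cdots$, $\gamma\in\F$, all of degree at most $0$. So the vertical lines correspond to the vectors $(\zeta_i\bmod s)\in\F^{n+1}$, and the three claims follow.

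For horizontal lines, first solve $y^q-y=t$ in $\F[[t]]$, and then substitute $z=x+\zeta$ to get
$$\zeta^\sigma-\zeta=-\frac{c\,t^\ell(\zeta+x^q)^2}{1+c\,t^\ell(\zeta+x^q)}.$$
The same argument applies because $\deg(t^\ell x^{2q})=0$.
\end{IEEEproof}

Let $\|f\|$ be the largest degree of the image of $f\in R_n$ under a line of either kind. Clearly, $\|ff'\|\le\|f\|+\|f'\|$.

\subsection{The codes}
Below $J$ denotes an ideal of $\F[s,t]$ that is generated by monomials and has finite codimension, and $J^{[q]}$ is generated by the $q$th powers of these monomials. Put
$$W_n(J)=R_n/JR_n=\prod_{P\in\Sigma_n}\F[s,t]/J.$$
A {\em vertical monomial} is an element of $W_n(J)$ that equals $y^js^at^b$ at the points of one vertical line and is zero elsewhere. Here $0\le j<q$ and $s^at^b\notin J$. A {\em horizontal monomial} is defined in the same way using $x^js^at^b$. Their degrees are, respectively,
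$$j+qb-2\ell a\quad\text{and}\quad j+qa-2\ell b.$$
By the Chinese remainder theorem, the monomials of each kind form a basis. For fixed $J$, conversion to and from these bases is done line by line, and is fast.

For real $d$, let $V(d)$ and $H(d)$ be spanned by the vertical and horizontal monomials of degree at most $d$. Thus $V(d)$ consists of the elements that, on every vertical line, come from a series in $\cV$ of degree at most $d$. In particular, if $\|f\|\le d$, then the class of $f$ lies in $V(d)\cap H(d)$.

{\em Example 1:} Let $J=(s,t)$ and $d\in\{0,\dots,q-2\}$. Then $V(d)\cap H(d)$ is the code of length $q^{n+2}$ whose restriction to every line lies in the RS code of dimension $d+1$. Each symbol has two disjoint recovering sets of size $d+1$. For other $J$ the symbols become truncated power series.

{\em Example 2:} Let $n=0$. The ring $R_0$ has the basis $x^iy^js^at^b$ with $0\le i,j<q$. Consider the conditions
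\begin{equation}\label{eq:base}
j+qb-2\ell a\le d,\qquad i+qa-2\ell b\le d.
\end{equation}
The basis elements with $s^at^b\notin J$ that satisfy the first condition lie in $V(d)$, and they span it by a dimension count. Likewise, the second condition describes $H(d)$. Hence $\|f\|\le d$ if and only if every basis element occurring in $f$ satisfies \eqref{eq:base}, and every element of $V(d)\cap H(d)$ is the class of such an $f$.

\section{Interpolation by circuits of linear size}\label{sec:int}

\subsection{Changing the level}
We use the fact that extraction of $q$th roots contracts degrees, which is familiar from the proof of Christol's theorem \cite{Chr}.

\begin{lemma}\label{lem:pack}
There is an integer $C>0$ such that for every $n\ge1$ there are $\F$-linear maps $\pk:R_n\to R_{n-1}$ and $\up:R_{n-1}\to R_n$ with $\up\pk=\mathrm{id}$ and the following properties.
\begin{enumerate}
\item They induce maps $W_n(J)\to W_{n-1}(J^{[q]})\to W_n(J)$, which are fast for fixed $J$.
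\item $\pk V(d)\subset V(qd+C)$ and $\up V(d)\subset V(d/q+C)$, and the same holds for $H$. Also, $\|\up f\|\le\|f\|/q+C$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
Regard $\cV$, $\cH$ and $\F[[s,t]]$ as $R_0$-algebras by means of a line or a point. Each of them is free over its subring of $q$th powers, with basis $x^iy^j$, $0\le i,j<q$. The same holds for $R_n$, which is \'etale over $R_0$. For $f=\sum f_{ij}^qx^iy^j$ put $\Phi_if=f_{i0}$. These operators are $\F$-linear, satisfy $\Phi_i(f^qf')=f\Phi_if'$, and commute with $R_0$-homomorphisms between our rings.

Sorting the monomials of $u\in\cV$ by their exponents modulo $q$, write $u=\sum_{a,j<q}s^ay^ju_{aj}^q$ with $\deg u_{aj}\le(\deg u)/q+2\ell$. Then $\Phi_iu=\sum u_{aj}\Phi_i(s^ay^j)$, and the $\Phi_i(s^ay^j)$ form a fixed finite subset of $R_0$. Therefore
\begin{equation}\label{eq:contract}
\deg\Phi_iu\le(\deg u)/q+C_0
\end{equation}
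for a constant $C_0>0$. The same bound holds in $\cH$.

By Lemma~\ref{lem:lines}, $\|z_n\|$ is finite. So for large $j$ the function $\theta=\Phi_0^jz_n$ satisfies $\|\theta\|\le2C_0$. Since $\Phi_0$ commutes with $\tau_\gamma$ and fixes $\F$, we still have $\tau_\gamma\theta=\theta+\gamma$. Define $\pi_if$ by
$$\sum_{i<q}(\pi_if)\,T^i=\sum_{\gamma\in\F}(\tau_\gamma f)\big(1-(T-\theta-\gamma)^{q-1}\big).$$
The right-hand side is Galois invariant, so $\pi_if\in R_{n-1}$. Setting $T=\theta$ gives $f=\sum\theta^i\pi_if$. Now put
$$\pk f=\sum_{i<q}x^i(\pi_if)^q,\qquad \up f=\sum_{i<q}\theta^i\,\Phi_if.$$
Then $\Phi_i\pk=\pi_i$, and so $\up\pk=\mathrm{id}$.

The same formulas define compatible maps on the product of copies of $\F[[s,t]]$ over all points, of $\cV$ over all vertical lines, and of $\cH$ over all horizontal lines. In each case the $\tau_\gamma$ permute the factors, and the invariants form the product of level $n-1$. On the first product, $\pk$ takes multiples of $J$ to multiples of $J^{[q]}$, and $\up$ does the reverse. Both act separately on each fiber of $\Sigma_n\to\Sigma_{n-1}$, which proves 1). On the other two products, \eqref{eq:contract} and the bound on $\|\theta\|$ give 2).
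\end{IEEEproof}

Put $A=2C$. The next lemma says that all codewords come from functions, with a loss of degree independent of the level.

\begin{lemma}\label{lem:ext}
For all $n,J,d$, every $u\in V(d)\cap H(d)\subset W_n(J)$ is the class of some $f\in R_n$ with $\|f\|\le d+A$. Consequently, if $J'\supset J$ is a monomial ideal and $I=J'W_n(J)$, then
\begin{multline}\label{eq:cancel}
I\cap\big(V(d)+H(d)\big)\\ \subset\big(I\cap V(d+A)\big)+\big(I\cap H(d+A)\big).
\end{multline}
\end{lemma}
\begin{IEEEproof}
The case $n=0$ is Example 2. For $n\ge1$, by induction, $\pk u$ is the class of some $f'\in R_{n-1}$ with $\|f'\|\le qd+C+A$. Then $f=\up f'$ has class $u$, and $\|f\|\le d+3C/q+C\le d+A$.

Now let $v+h\in I$ with $v\in V(d)$ and $h\in H(d)$. The image of $v$ in $W_n(J')$ lies in $V(d)\cap H(d)$, so it is the class of some $f$ with $\|f\|\le d+A$. The required decomposition is $(v-f)+(h+f)$.
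\end{IEEEproof}

\subsection{The splitting problem}
Write $W^w$ for $W_n((s^w,t^w))$. Modulo terms of higher order in $s,t$, the vertical monomials with given $a,b$ span all the elements $\lambda s^at^b$, $\lambda\in\F^{\Sigma_n}$, and so do the horizontal ones. Therefore the vertical monomials with $a\ge b$ together with the horizontal monomials with $a<b$ form a basis of $W^w$. We call it the {\em mixed basis}.

For fixed $w$, expansion in this basis is fast. Go through the pairs $(a,b)$ in the order of increasing $a+b$. For each pair, interpolate the current coefficients of $s^at^b$ along every line of the appropriate kind and subtract the result.

A linear map $\Lambda:W^w\to W^w$ is called a {\em $(d,d',w)$-splitter} if
$$\Lambda u\in V(d'),\qquad u-\Lambda u\in H(d')$$
for all $u\in V(d)+H(d)$. Put
$$d_0=q+A,\qquad B=2C+2,\qquad B'=B+2A+q,$$
and fix an integer $w_0$ such that
\begin{equation}\label{eq:w0}
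\nu w_0>d_0+A+B,\qquad (q-1)w_0\ge qd_0+C.
\end{equation}
A $(d_0,d_0+B,w_0)$-splitter is called {\em basic}. The key point is that one use of a basic splitter suffices for any larger degree.

\begin{lemma}\label{lem:amp}
Fix $d\ge q$ and $w\ge w_0+d$. On every level there is a $(d,d+B',w)$-splitter that preserves the ideal $(s,t)W^w$ and is computed by one call to any given basic splitter of that level and $O(q^n)$ further gates.
\end{lemma}
\begin{IEEEproof}
Let $i\ge1$ be the integer with $q+\nu(i-1)\le d<q+\nu i$. Note that $\nu i\le d$, so $w-i\ge w_0$. Multiplication by $st$ raises the degree of a monomial of either kind by $\nu$. We describe a linear procedure and verify it for $u\in V(d)+H(d)$.

{\em Step 1.} Expand $u$ in the mixed basis. Let $v_1$ and $h_1$ be the sums of the vertical and of the horizontal terms with $\min(a,b)<i$. Each of these terms has degree at most $q-1+\nu\min(a,b)\le d$. The remaining terms are divisible by $(st)^i$, so
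$$u-v_1-h_1=(st)^iu_1,\qquad u_1\in W^{w-i}.$$
Apply \eqref{eq:cancel} with $I=(st)^iW^w$ and divide by $(st)^i$. Since $d+A-\nu i<d_0$, we obtain $u_1\in V(d_0)+H(d_0)$.

{\em Step 2.} Apply the basic splitter to the image of $u_1$ in $W^{w_0}$. Expand the two resulting parts in vertical and in horizontal monomials, respectively, and use the same expansions to lift them to $v_2\in V(d_0+B)$ and $h_2\in H(d_0+B)$ in $W^{w-i}$. Then $u_2=u_1-v_2-h_2$ lies in $I'=(s^{w_0},t^{w_0})W^{w-i}$.

{\em Step 3.} By \eqref{eq:cancel}, $u_2=v_3+h_3$ with $v_3\in I'\cap V(d_0+A+B)$ and $h_3\in I'\cap H(d_0+A+B)$. A vertical monomial in $I'$ with $b\ge a$ has $b\ge w_0$, and hence degree at least $\nu w_0$. By \eqref{eq:w0}, no such monomial occurs in $v_3$. Similarly, no horizontal monomial with $a\ge b$ occurs in $h_3$. Thus $v_3$ is the vertical part of the expansion of $u_2$ in the mixed basis, and we compute it in this way.

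Output $\Lambda u=v_1+(st)^i(v_2+v_3)$. Then $u-\Lambda u=h_1+(st)^i(h_2+h_3)$, and both elements have degree at most $d+d_0+A+B=d+B'$. If $u\in(s,t)W^w$, then $v_1$ has no terms with $a=b=0$, so $\Lambda u\in(s,t)W^w$.
\end{IEEEproof}

\begin{proposition}\label{prop:split}
There is a fast sequence of basic splitters.
\end{proposition}
\begin{IEEEproof}
On level $0$ a basic splitter exists by linear algebra. Let $n\ge1$. By \eqref{eq:w0}, Lemma~\ref{lem:amp} applies on level $n-1$ with $d=qd_0+C$ and $w=qw_0$. Let $\Lambda$ be the resulting splitter. By Lemma~\ref{lem:pack} and the identity $u-\up\Lambda\pk u=\up(\pk u-\Lambda\pk u)$, the map $\up\Lambda\pk$ is a $(d_0,d',w_0)$-splitter on level $n$, where
$$d'=\frac{qd_0+C+B'}q+C=d_0+\frac{7C+2}q+1+C\le d_0+B.$$
So it is basic. The sizes of these circuits satisfy $T_n\le T_{n-1}+O(q^n)$, whence $T_n=O(q^n)$.
\end{IEEEproof}

\subsection{Interpolation}
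Put $\mu=q+B'+A$. This integer does not depend on the precision $w$ below.

\begin{theorem}\label{thm:int}
For every fixed $w$ there is a fast map that sends a vector $\lambda\in\F^{\Sigma_n}$ to the class in $W^w$ of a function $f\in R_n$ with $\|f\|\le\mu$ and $f|_{\Sigma_n}=\lambda$.
\end{theorem}
\begin{IEEEproof}
We may assume that $w\ge w_0+q$. Lagrange interpolation of $\lambda$ along the vertical and the horizontal lines gives $v\in V(q)$ and $h\in H(q)$ with $v-h\in(s,t)W^w$. Let $\Lambda$ be the fast $(q,q+B',w)$-splitter given by Lemma~\ref{lem:amp} and Proposition~\ref{prop:split}. The element
$$v-\Lambda(v-h)=h+\big((v-h)-\Lambda(v-h)\big)$$
lies in $V(q+B')\cap H(q+B')$ and reduces to $\lambda$ modulo $(s,t)$. Now apply Lemma~\ref{lem:ext}.
\end{IEEEproof}

\section{An optimal tower of curves}
Restrict the tower to the diagonal $x=y$, on which $t=s$. The ring $R_n/(x-y)$ defines an \'etale cover of the affine $s$-line of degree $N=q^{n+1}$. The fiber over $s=0$ is a set $S=S_n$ of $N$ rational points. Let $X_n$ be the smooth projective model of this curve.

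\subsection{The genus}
We estimate ramification by the radius of convergence of Taylor series, as in \cite{AS}. The argument is self-contained, and we make no claim that the curves themselves are new.

\begin{proposition}\label{prop:genus}
The curve $X_n$ is absolutely irreducible, and its genus satisfies $g_n-1<N/(\ell-1)$. Thus the tower meets the Drinfeld--Vl\u{a}du\c{t} bound.
\end{proposition}
\begin{IEEEproof}
Let $\Omega\supset\bar\F(s)$ be a complete algebraically closed valued field with $|s|>1$, and put $M=|s|^{1/(\ell-1)}$. Put $\xi_0=1$ and choose $\xi_i\in\Omega$ with
$$\xi_i^q-\xi_i=s\,\xi_{i-1}^\ell,\qquad i\ge1.$$
For any such choice, induction gives $|\xi_i|^\ell=M^{1-\ell^{-i}}$. Let $L_i=\bar\F(s,\xi_1,\dots,\xi_i)$. The series $a=\sum\xi_{2i}^\ell c^i$ and $b=\sum\xi_{2i+1}c^i$ satisfy $b^\sigma=b+sa$ and $a^\sigma=a+cs^\ell b^\sigma$. Hence $z=b/a$ solves \eqref{eq:tower} with $t=s$, and $z_n\in\xi_{2n+1}+L_{2n}$.

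By separability, $s\mapsto s+\Delta$ extends to a homomorphism $L_i\to\Omega[[\Delta]]$ of the form $f\mapsto\tilde f=f+(df/ds)\Delta+\cdots$. Write $\tilde\xi_i=\xi_i+e_i$. Then $e_0=0$ and
\begin{equation}\label{eq:phi}
e_i^q-e_i=\phi_i:=\Delta\,\xi_{i-1}^\ell+(s+\Delta)e_{i-1}^\ell.
\end{equation}
For rational $0\le\rho<2$ let $\cT$ be the ring of series that converge on the closed disk $|\Delta|\le M^{\rho-2}$. Denote its Gauss norm by $|\cdot|$ and put $E(u)=1+\log_M|u|$. If $e_{i-1}\in\cT$, then the values of $E$ on the two terms of $\phi_i$ are
\begin{equation}\label{eq:E}
\rho-\ell^{1-i}\quad\text{and}\quad\ell E(e_{i-1}).
\end{equation}
If $E(\phi_i)<1$, then $e_i=-\phi_i-\phi_i^q-\cdots$ lies in $\cT$ and equals $-\phi_i$ up to terms of smaller norm.

If $e_1,\dots,e_i\in\cT$, then $\tilde f$ is a unit of $\cT$ for every nonzero $f\in L_i$. Indeed, a nonzero element of $\bar\F[s,\xi_1,\dots,\xi_i]$ divides a nonzero polynomial in $s$, and $s+\Delta-\gamma$ is a unit of $\cT$ for all $\gamma\in\bar\F$.

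{\em Irreducibility.} Let $n\ge1$ and $\rho=2\ell^{-n}$. By \eqref{eq:E}, $E(\phi_i)<0$ for $i\le n$. For $i=n+1$ the first term in \eqref{eq:phi} dominates, and $E(\phi_i)=\ell^{-n}$. For $n+1<i\le2n+1$ the second term dominates, because $\ell^{1-n}>\rho$. Thus for $0\le j\le n$ the series $\phi_{n+1+j}$ is a constant multiple of $\Delta^{\ell^j}$ up to terms of smaller norm, and $E(\phi_{n+1+j})=\ell^{j-n}$. In particular, $e_1,\dots,e_{2n}\in\cT$ and $|\phi_{2n+1}|=1$. The reduction of $\phi_{2n+1}$ in the residue ring of $\cT$, which is a polynomial ring in one variable, is a nonconstant monomial.

Suppose that $[L_{2n+1}:L_{2n}]<q$. By Artin--Schreier theory, $\gamma s\xi_{2n}^\ell=f^p-f$ for some $\gamma\in\F^*$ and $f\in L_{2n}$. Then $u=\tilde f-f\in\cT$ has no constant term and satisfies $u^p-u=\gamma\phi_{2n+1}$, so $|u|=1$. But if $\bar u$ is a nonzero polynomial without constant term, then $\bar u^p-\bar u$ has at least two terms, a contradiction. Hence $z_n$ has degree $q$ over $L_{2n}$, and so also over $\bar\F(z_0,\dots,z_{n-1})$. By induction, $X_n$ is absolutely irreducible.

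{\em The genus.} Let $\rho=0$. By \eqref{eq:E}, $E(e_i)\le0$ for all $i$. The constant term of a unit of $\cT$ strictly dominates its other terms, so $|df/ds|<M^2|f|$ for all nonzero $f\in L_{2n+1}$. Every geometric point $P$ of $X_n$ over $s=\infty$ arises from some choice of the $\xi_i$. Taking $f$ to be a local parameter at $P$, we get
$$v_P(ds)<\frac{2}{\ell-1}\,|v_P(s)|-1.$$
Elsewhere $ds$ has no zeros or poles. Summing over $P$ gives $2g_n-2<2N/(\ell-1)$.
\end{IEEEproof}

{\em Example 3:} The curve $X_1$ is $z_1^q-z_1=-(x^q-x)^\ell x^{2q}$. It has $q^2$ affine rational points and genus $\ell(q-1)$.

\subsection{Interpolation on the curves}
The function $s$ is a local parameter at every point of $S$, and $1/s\in L(S)$. The {\em expansion to precision $w$} of a function on $X_n$ is the collection of its Laurent series modulo $s^w$ at all the points of $S$. Its coefficients are vectors in $\F^S$.

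\begin{proposition}\label{prop:tail}
Fix $m>\mu$ and $w\ge0$. There is a fast map that takes arbitrary prescribed coefficients of $s^{-m},\dots,s^{-\mu-1}$ to the expansion to precision $w$ of a function in $L(mS)$ with these coefficients.
\end{proposition}
\begin{IEEEproof}
Let $f\in R_n$ satisfy $\|f\|\le\mu$, and let $\sum_r\chi_rT^{q^n-r}$ be its characteristic polynomial over $R_0$. Under a line of level $0$, the roots of this polynomial are the images of $f$ under the $q^n$ lines that extend it. Hence $\|\chi_r\|\le r\mu$. Adding the two inequalities \eqref{eq:base}, we see that every basis element occurring in $\chi_r$ has $i+j+\nu(a+b)\le2r\mu$. Since $\nu\ge q/2$, the total degree of $\chi_r$ in $x,y$ is at most $4r\mu$.

Therefore the pole divisor of $f|_{X_n}$ is at most $4\mu$ times that of $x$, and so at most $\mu$ times that of $s$. It follows that $s^{-e}f|_{X_n}\in L(eS)$ for all $e\ge\mu$. Setting $t=s$ in Theorem~\ref{thm:int}, we obtain a fast map that returns, to any fixed precision, a function in $L(eS)$ with a prescribed coefficient of $s^{-e}$. Use it for $e=m,m-1,\dots,\mu+1$ to correct one coefficient at a time, and add up the results.
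\end{IEEEproof}

\section{Encoding AG codes on the tower}
Proposition~\ref{prop:tail} produces one function with given leading terms, whereas an encoder has to produce all of $L(G)$. We pass from one to the other by a second recursion.

\subsection{Three operations}
\begin{lemma}\label{lem:prec}
For fixed $w$ there is a fast map that takes the expansion of any $f\in L(\mu S)$ to precision $\mu+2$ to its expansion to precision $w$.
\end{lemma}
\begin{IEEEproof}
Assume that $w>\mu+2$, and let $\phi=\sum_{\mu+2<i\le w}\phi_is^{-i}$ with $\phi_i\in\F^S$. By Proposition~\ref{prop:tail}, there is $F\in L((w-2)S)$ such that $\psi=\phi-s^{-2}F$ has poles of order at most $\mu+2$, and the map $\phi\mapsto\psi\bmod s^\mu$ is fast. The differential $fFs^{-2}ds=-fF\,d(1/s)$ is regular outside $S$. By the residue theorem,
$$\sum_{P\in S}\operatorname{res}_P(f\phi\,ds)=\sum_{P\in S}\operatorname{res}_P(f\psi\,ds).$$
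The left-hand side pairs $\phi$ with the required coefficients of $f$, and the right-hand side pairs $\psi\bmod s^\mu$ with the given ones. So the required coefficients are obtained by the transpose of a fast map. It is fast by the transposition principle, according to which transposing a circuit changes its size by at most a constant times the number of gates, inputs and outputs \cite[Ch.~13]{BCS}.
\end{IEEEproof}

From now on, the support of $G$ avoids $S$.

\begin{lemma}\label{lem:ml}
Fix $\epsilon>0$ and $m\ge1$, and let $\deg G\ge2g_n-2+\epsilon N$. There is a fast map that takes any $\phi=\sum_{i=1}^m\phi_is^{-i}$, $\phi_i\in\F^S$, to the expansion to precision $1$ of a function in $L(G+mS)$ with principal part $\phi$ at $S$.
\end{lemma}
\begin{IEEEproof}
Let $K=\dv(ds)$, whose support avoids $S$. Fix a power $Q$ of $q$ with $Q\epsilon>\mu+1$, and put
$$D=Q(G-K)+K-\mu S.$$
Since $\deg(D-S)>2g_n-2$, there is $h\in L(D)$ whose expansion at every point of $S$ begins with $s^\mu$. By Proposition~\ref{prop:tail} we can compute, to precision $Q$, a function $F\in L((Qm+\mu)S)$ such that $hF$ has principal part $\sum\phi_is^{-Qi+Q-1}$ at $S$. Then
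$$\dv(hF\,ds)\ge-Q(G-K+mS).$$

Let $\Car$ be the Cartier operator iterated $\log_pQ$ times \cite{Serre}. It preserves regularity at every place and satisfies $\Car(u^Q\omega)=u\Car\omega$. At a point of $S$ it is given by
$$\Car\Big(\sum b_js^jds\Big)=\sum b_{Qj+Q-1}s^jds.$$
Define $f$ by $f\,ds=\Car(hF\,ds)$. The first two properties give $\dv(f\,ds)\ge-(G-K+mS)$, so $f\in L(G+mS)$. The third shows that $f$ has principal part $\phi$, and that its constant term is the coefficient of $s^{Q-1}$ in $hF$. Multiplication and division by the expansion of $h$ are done point by point, so they are fast.
\end{IEEEproof}

\begin{lemma}\label{lem:desc}
Fix $m\ge0$. There are constants $m_1,m_2>\mu$ with the following property. If $n\ge1$ and $0\le\deg G\le N$, then there are $\F$-linear maps
$$\alpha_1,\alpha_2:L(m_1S_{n-1})\to L(G+m_2S_n)$$
whose images span a space containing $L(G+mS_n)$. For fixed $w\ge0$, the expansion of $\alpha_if$ to precision $w$ is a fast function of the expansion of $f$ to precision $q(w+m_2)$.
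\end{lemma}
\begin{IEEEproof}
Put $Y=X_{n-1}$ and $S'=S_{n-1}$. Let $\cE$ be the direct image of $\cO(G)$ on $Y$, and let $\cF$ be the sheaf $\cO_Y$ on which functions act through their $q$th powers. Both are vector bundles of rank $q$. For a divisor $D$ on $Y$, the cohomology of $\cE(D)$ is that of $G+D$ on $X_n$ (with $D$ pulled back), and the cohomology of $\cF(D)$ is that of $qD$ on $Y$. By Riemann--Roch and Proposition~\ref{prop:genus}, both bundles have degree $O(N)$ in absolute value, and $H^1(\cE(D))=H^1(\cF(D))=0$ if $\deg D\ge|S'|$.

In particular, $\cF(2S')$ has $q$ global sections that are independent at a point of $S'$. Their determinant vanishes on a divisor $Z$ of degree $O(N)$, and Cramer's rule embeds $\cF$ in $\cO_Y(Z)^q$. Hence the bundle $\cM=\mathcal{H}om(\cF,\cE)$ contains $\cE(-Z)^q$ with a torsion quotient, and
\begin{equation}\label{eq:van}
H^1(\cM(D))=0\quad\text{if}\quad\deg D\ge\deg Z+|S'|.
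\end{equation}

Using \eqref{eq:van} and Riemann--Roch, make the following choices with successively large constants $j_1,j_2,j_3$.
\begin{enumerate}
\item A section $\alpha_1$ of $\cM(j_1S')$ that is invertible at all the points of $S'$. The zero divisor $Z_1$ of $\det\alpha_1$ has degree $O(N)$.
\item A section $\alpha_2$ of $\cM(j_2S')$ that is invertible at all the points of $S'$ and $Z_1$. The zero divisor $Z_2$ of $\det\alpha_2$ has degree $O(N)$ and is disjoint from $Z_1$.
\item A function $u\in L(j_3S')$ with $u\equiv0\bmod Z_1$ and $u\equiv1\bmod Z_2$.
\end{enumerate}
For $f\in H^0(\cE(mS'))=L(G+mS_n)$ put $f_1=\alpha_1^{-1}(uf)$ and $f_2=\alpha_2^{-1}((1-u)f)$. Then $f=\alpha_1f_1+\alpha_2f_2$. By Cramer's rule, both $f_i$ lie in $H^0(\cF((m+j_3)S'))=L(q(m+j_3)S')$. So we can take $m_1=q(m+j_3)$ and $m_2=m+j_1+j_2+j_3$.

The $\alpha_i$ are $\cO_Y$-linear, with poles of order at most $m_2$ at $S'$. Therefore they act on expansions separately at each point of $S'$, with the stated loss of precision.
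\end{IEEEproof}

\subsection{The encoder}
\begin{theorem}\label{thm:main}
Let $q\ge16$ be a square prime power and let $\epsilon>0$. There is a constant $c(q,\epsilon)$ such that for every $n$ and every divisor $G$ on $X_n$ whose support avoids $S_n$ and whose degree satisfies
$$2g_n-2+\epsilon N\le\deg G<N,$$
the code $\cC(G)$ of length $N=q^{n+1}$ has an encoder of size at most $c(q,\epsilon)N$.
\end{theorem}
\begin{IEEEproof}
We first construct circuits $\cG_n$ whose image is exactly the space of expansions of $L(\mu S_n)$ to precision $\mu+2$. The circuit $\cG_0$ has constant size. Suppose that $\cG_{n-1}$ is given.

Every element of $L(m_1S_{n-1})$ is the sum of a function returned by Proposition~\ref{prop:tail} and an element of $L(\mu S_{n-1})$. By Lemma~\ref{lem:prec}, one copy of $\cG_{n-1}$ and $O(N)$ further gates therefore produce the space $L(m_1S_{n-1})$ to any fixed precision. Apply $\alpha_1$ and $\alpha_2$ to two such circuits and add the results. For $G$ and $m$ as in Lemma~\ref{lem:desc}, this produces, to precision $\mu+2$, a space $U$ with
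\begin{equation}\label{eq:U}
L(G+mS_n)\subset U\subset L(G+m_2S_n).
\end{equation}

Take $G=0$ and $m=\mu$. From $f\in U$ subtract the function that Proposition~\ref{prop:tail} returns for the coefficients of $s^{-m_2},\dots,s^{-\mu-1}$ in $f$. The result lies in $L(\mu S_n)$. If $f$ was already in this space, then by linearity the subtracted expansion is zero. This defines $\cG_n$. The sizes satisfy
$$|\cG_n|\le2|\cG_{n-1}|+O(q^n),$$
so $|\cG_n|=O(q^n)$ because $q>2$.

Now let $G$ be as in the statement. We may assume that $n\ge1$, so $g_n\ge1$ and $\deg G>0$. Use \eqref{eq:U} with $m=0$, remove the principal parts at $S_n$ in the same way by Lemma~\ref{lem:ml}, and output the constant terms. This circuit has size $O(N)$, and its image is exactly $\cC(G)$. Finally, keep $\dim\cC(G)$ inputs whose columns in the matrix of the circuit are independent, and set the other inputs to zero.
\end{IEEEproof}

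{\em Remark 5.1:} The dual of $\cC(G)$ is $\cC(\dv(ds/s)+S-G)$. If also $\deg G\le(1-\epsilon)N$, then the theorem applies to the dual code, and by transposition the syndrome map of $\cC(G)$ has a circuit of size $O(N)$.

{\em Remark 5.2:} The theorem concerns the size of the circuit, but the construction is effective. The proof of Lemma~\ref{lem:lines} gives $\|z_n\|\le\ell n$ for $n\ge1$, so Sect.~\ref{sec:int} needs the expansions of $z_n$ only to precision $O(n)$. The function $h$ and the maps $\alpha_i$, which are determined by the images of $1,x,\dots,x^{q-1}$, are found by linear algebra in Riemann--Roch spaces of dimension $O(N)$. Polynomial-time algorithms for such spaces are given in \cite{Hess}.

\subsection{Asymptotic bounds}
\begin{proposition}\label{prop:tvz}
Let $q\ge16$ be a square prime power and let
$$\frac1{\sqrt q-1}<R<1-\frac1{\sqrt q-1}.$$
There is a sequence of $q$-ary AG codes of asymptotic rate $R$ that attain the bound \eqref{eq:tvz} and have encoders of size $O(N)$.
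\end{proposition}
\begin{IEEEproof}
Take $G$ of degree $\lfloor(R+\frac1{\ell-1})N\rfloor$, moved off $S$ by weak approximation. By Proposition~\ref{prop:genus}, $g_n/N\to1/(\ell-1)$. For large $n$, Theorem~\ref{thm:main} applies with any fixed positive $\epsilon<R-\frac1{\ell-1}$.
\end{IEEEproof}

The same encoders serve for LRC codes. Recall that a code has locality $r$ if each symbol is determined by $r$ other symbols.

\begin{proposition}\label{prop:lrc}
Let $q\ge16$ be a square prime power, let $r\ge1$ be such that $r+1$ divides $q$, and let $0<\delta<1-2/(\sqrt q-1)$. There are $q$-ary codes with locality $r$ and encoders of size $O(N)$ whose asymptotic relative distance is at least $\delta$ and whose asymptotic rate satisfies
\begin{equation}\label{eq:lrc}
R\ge\frac r{r+1}\Big(1-\delta-\frac1{\sqrt q-1}\Big).
\end{equation}
\end{proposition}
\begin{IEEEproof}
Let $\Gamma$ be a subgroup of order $r+1$ of $\{\tau_\gamma\}$, and let $I$ be the augmentation ideal of $\F[\Gamma]$. Take $G$ of degree $(1-\delta+o(1))N$, pulled back from $X_{n-1}$, and put $L=L(G)$. Consider the subcode of $\cC(G)$ given by $IL=\sum_{\tau\in\Gamma}(\tau-1)L$. Its words sum to zero over each orbit of $\Gamma$, so it has locality $r$. It is the image of a circuit formed of $r$ encoders for $\cC(G)$ and $O(N)$ further gates. Discarding dependent inputs gives an encoder.

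It remains to estimate $\dim IL$. The curve $X_n/\Gamma$ has at least $N/(r+1)$ rational points. By the Drinfeld--Vl\u{a}du\c{t} bound and Proposition~\ref{prop:genus}, its genus is at least $g_n/(r+1)-o(N)$. Since $\deg G>2g_n-2$, the divisor on $X_n/\Gamma$ below $G$ is nonspecial, and so
$$\dim L^\Gamma\le(\dim L)/(r+1)+o(N).$$
The algebra $\F[\Gamma]$ is local and self-injective, and its socle is spanned by the trace element. Write $L=\F[\Gamma]^a\oplus L'$, where $L'$ has no free summand, and put $b=\dim L'^{\,\Gamma}$. Then $L'$ embeds in $\F[\Gamma]^b$ and is annihilated by the trace, so $\dim L'\le rb$. Therefore $\dim L\le a+r\dim L^\Gamma$, and
$$\dim IL\ge ra\ge\frac r{r+1}\dim L-o(N),$$
which gives \eqref{eq:lrc}.
\end{IEEEproof}

For $r=\sqrt q-1$ the bound of \cite{BTV} has $3/(\sqrt q+1)$ in place of the last term of \eqref{eq:lrc}; see \cite{LMX} for other values of $r$. Thus linear-size encoding entails no loss of rate compared with \cite{BTV}.

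\section{Concluding remarks}
The constant in Theorem~\ref{thm:main} is large, and the encoders are not systematic. The method does not reach the rates $R\le1/(\sqrt q-1)$, because Lemma~\ref{lem:ml} needs $\deg G$ to exceed the canonical degree. We also have not proved the theorem for the Garcia--Stichtenoth curves; the missing ingredient there is an analog of Proposition~\ref{prop:tail}. Finally, \cite{NW} asks for codes on or above the GV bound that are both encodable and decodable in linear time. Proposition~\ref{prop:tvz} gives encoders of linear size above the GV bound for every square $q\ge49$, but we do not know how to decode these codes up to half their designed distance in linear time.

\end{document}
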